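# On superconductivity in the BCS model with a pairing interaction of finite range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider spin-1/2 fermions on $\mathbb Z^d$, $d\ge3$, with an attractive pairing interaction of strength $g$ and finite range $R$. We prove that for every partially filled band, every $g>0$ and every $T_0$ below the BCS critical temperature, a sufficiently large fixed $R$ produces off-diagonal long-range order at all temperatures $0<T\le T_0$. We show that the order parameter, defined by taking the infinite volume and zero field limits first, converges as $R\to\infty$ to the solution of the BCS gap equation, uniformly down to $T=0$. The results extend to an additional Hubbard attraction of any strength. The proof compares the Gibbs state with a maximum entropy state through a scaling inequality for stable polynomials.

## 1. Introduction and main results

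The pairing Hamiltonian of Bardeen, Cooper and Schrieffer [B+57] is the basic model of superconductivity. It is solvable because an electron pair may jump between any two points of the sample with the same amplitude. A long-standing problem is to prove that a weakly interacting Fermi gas is still superconducting when the attraction has finite range, so that the phase of the pairs can fluctuate in space. We prove this for pairing interactions of sufficiently large finite range.

Let $d\ge3$ and $\Lambda=(\mathbb Z/L\mathbb Z)^d$. Let $c_{x\sigma}$, for $x\in\Lambda$ and $\sigma\in\{\uparrow,\downarrow\}$, be the fermion annihilation operators, realized as real matrices. We put
$$K_0=\sum_{x,y,\sigma}t(x-y)c^*_{x\sigma}c_{y\sigma},\qquad b_x=c_{x\downarrow}c_{x\uparrow},\qquad B=\sum_x(b_x+b_x^*).$$
Here $t:\mathbb Z^d\to\mathbb R$ is even and finitely supported, and $-t(0)$ is the chemical potential. In this section we assume that the band is partially filled, that is, $e(k)=\sum_x t(x)\cos(k\cdot x)$ takes both signs.

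Fix $g>0$ and an even, continuous, compactly supported function $j:\mathbb R^d\to[0,\infty)$ with $j(0)>0$. The *BCS Hamiltonian of range $R$* is
$$H_R=K_0-\sum_{x,y}J_R(x-y)\,b_x^*b_y,\qquad J_R(x)=\frac{g\,j(x/R)}{\sum_{y\in\mathbb Z^d}j(y/R)}.$$
The *BCS critical temperature* $T_c$ is defined by
$$g\int_{[-\pi,\pi]^d}\frac{\tanh\bigl(e(k)/2T_c\bigr)}{2e(k)}\,\frac{dk}{(2\pi)^d}=1.$$
Since $\int dk/|e(k)|=\infty$, we have $T_c>0$ for every $g>0$.

**(1.1) Theorem.** *For every $T_0<T_c$ there is an $R_0$ such that for all $R\ge R_0$ and $0<T\le T_0$, the Gibbs state of $H_R$ at temperature $T$ satisfies*
$$\liminf_{L\to\infty}\ \frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}\langle b_x^*b_y\rangle>0 .$$

This is off-diagonal long-range order in the sense of Yang [Ya62]. The range stays fixed as $L$ grows, the coupling may be arbitrarily weak, and no field is applied.

**(1.2) The maximum entropy state.** The Gibbs state of the quadratic Hamiltonian $K_0-\Delta B$ has the largest entropy among all states with the same expectations of $K_0$ and $B$. Its quasi-particles are independent, and as $L\to\infty$ the expectation of $b_x$ tends to
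$$F(\Delta)=\int\frac{\Delta}{2E(k)}\tanh\frac{E(k)}{2T}\,\frac{dk}{(2\pi)^d},\qquad E(k)=\sqrt{e(k)^2+\Delta^2}.$$
Let $r(T)$ be the largest solution of the *gap equation* $r=F(gr)$. It is positive exactly when $T<T_c$.

The *pressure* and the *order parameter* of $H_R$ are
$$p_R(h)=\lim_{L\to\infty}\frac T{|\Lambda|}\ln\operatorname{Tr}e^{-(H_R-hB)/T},\qquad m_R(T)=\lim_{h\downarrow0}\frac{p_R(h)-p_R(0)}{2h}.$$
Pressures at $T=0$ are defined as limits as $T\downarrow0$. The inequality $m_R(T)>0$ means that the gauge symmetry is spontaneously broken.

**(1.3) Theorem.** *As $R\to\infty$, we have $m_R(T)\to r(T)$ uniformly on every interval $0\le T\le T_0$.*

**(1.4) The method.** Our argument has a loose parallel in Barvinok's work [Ba10] on 0-1 matrices with prescribed margins. These are enumerated by the polynomial $\prod(1+w_{ik}x_iy_k)$. Scaling its variables produces a maximum entropy model with independent entries, and the van der Waerden inequality bounds the loss in passing back to the true model. It follows that sums over large sets of entries are close to their maximum entropy values.

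In our setting, the same polynomial, with $b_x^*$ and $b_y$ substituted for the variables, describes a short time step of the pairing interaction. The independent model is that of Section 1.2, and we show that averages of $b_x$ over large blocks are close to $r$.

A bound on the partition function alone cannot suffice here. It loses a factor exponential in $L^d$, while a slow rotation of the phase costs energy of order $L^{d-2}$. We therefore bound the loss in the *second derivative* with respect to the scaling (Lemma 7.2). As in Gurvits's proof of the van der Waerden inequality [Gu08], we use stability and treat one variable at a time.

## 2. Extensions: the Hubbard attraction

We now drop the assumption on the signs of $e(k)$, fix any $U\ge0$, and put
$$K=K_0-U\sum_x b_x^*b_x,\qquad H_R=K-\sum_{x,y}J_R(x-y)\,b_x^*b_y .$$
Thus $K$ is the attractive Hubbard Hamiltonian. We define $p_R$ and $m_R$ as before, and we let $p(\Delta)$ be the pressure of $K-\Delta B$.

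**(2.1) Lemma.** *For every $T\ge0$, the function $p$ is differentiable on $(0,\infty)$. The function $F=p'/2$ is non-decreasing with values in $(0,1]$, and $F(\Delta)/\Delta$ is strictly decreasing.*

*Let $r=r(T)$ be the positive solution of $r=F(gr)$ if there is one, and let $r=0$ otherwise. Then $r(T)$ is continuous. For every $0<\gamma<1$ there is a $\delta=\delta(\gamma,g)$ with $0<\delta<\min(\gamma,g\gamma)$ such that for all $0\le a\le1$,*
$$a\le F(ga+\delta)+\delta\quad\Longrightarrow\quad a\le r+\gamma,\tag{2.1.1}$$
$$a\ge\gamma\ \text{ and }\ a\ge F(ga-\delta)-\delta\quad\Longrightarrow\quad a\ge r-\gamma.\tag{2.1.2}$$

In particular, $r(T)>0$ exactly when the pair susceptibility $\lim_{\Delta\downarrow0}F(\Delta)/\Delta$ of the Hubbard model exceeds $1/g$.

**(2.2) Theorem.** *For all $T_0>0$ and $0<r_0<1$ there is an $R_0$ such that the following holds for $R\ge R_0$.*

1. *We have $|m_R(T)-r(T)|\le r_0$ for all $0\le T\le T_0$.*
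2. *If $0<T\le T_0$ and $r(T)\ge r_0$, then the Gibbs state of $H_R$ satisfies*
$$\liminf_{L\to\infty}\ |\Lambda|^{-2}\sum_{x,y}\langle b_x^*b_y\rangle>0.$$

## 3. Comparisons with the literature

**(3.1) Infinite range.** The model with $J=g/|\Lambda|$ is rigorously understood, see [Ha62] and [BP13]. There is also a rigorous theory of the BCS functional, which restricts attention to quasi-free states [HS16].

The Kac limit $R\to\infty$ for lattice fermions is studied in [B+22]. Convergence of pressures bounds $m_R$ from above but not from below. Indeed, the pressures also converge for $d\le2$, where $m_R(T)=0$ for all $R$ and all $T>0$. Theorem 1.1 is thus a counterpart, for BCS theory, of the liquid-vapor transition at large finite range established in [L+99].

**(3.2) Finite range.** A renormalization group approach to weak coupling was proposed in [F+93]. Pairing order is known in special situations:

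- in attractive Hubbard ground states on bipartite lattices with unequal parts [SQ93];
- in a reflection positive model with strong nearest-neighbor pairing [Ko22];
- very recently, in the half-filled attractive Hubbard model at strong coupling [Ne26].

We know of no earlier proof for a translation-invariant interaction of finite range that covers arbitrarily weak coupling and every partially filled band.

**(3.3) Sources of the tools.** Lemma 4.1 is a Lee–Yang theorem, and we claim no novelty for it. Its proof combines the method of [LS81] with a semigroup argument known from the sign problem [We17]. A Lee–Yang theorem for interacting fermions appears in [R+26]. The susceptibility inequalities of Section 4.2 are classical, see [D+78].

A descent from a fully pinned system, with a bound proved for all sets of pins at once, is used together with stable polynomials in the proof of spontaneous magnetization for the Heisenberg ferromagnet [Op26]. That proof rests on a positive loop representation, which we do not have. Our new ingredients are Lemma 7.2 and its use in Section 8.

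**(3.4) Open questions.** Our $R_0$ depends on $g$. We do not treat a fixed range with $g\to0$, and in particular we do not treat the pure Hubbard model. Above $T_c$ we prove only that $m_R\to0$. Ground states in dimension two are also not covered.

## 4. Preliminaries: stable polynomials and correlations

From now on $0<T\le T_0$ and $\beta=1/T$, unless stated otherwise. Positive constants $c,C$ depend only on $d,t,U,g,j,T_0,r_0$. The range $R$ is large, and $L$ is large in terms of $R$.

Let $\mathbb H$ be the open upper half-plane. A polynomial is *stable* if it does not vanish when all its variables lie in $\mathbb H$. Each of the following operations takes a stable polynomial to a stable polynomial or to zero, see [LS81] and [BB09]:

- identifying variables, or multiplying them by positive numbers;
- giving a variable a real value;
- applying $1-a\,\partial_1\partial_2$ with $a\ge0$;
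- discarding the terms of degree at least two in a variable.

If $f$ is stable, has real coefficients and has degree at most one in each variable, then by [Br07]
$$\partial_1f\,\partial_2f\ \ge\ f\,\partial_1\partial_2f\quad\text{at all real points.}\tag{4.0}$$

An *average* is a convex combination of the operators $b_x$. We call a Hamiltonian *admissible* if, up to an additive constant, it has the form
$$H=K-\sum_{x,y}W_{xy}b_x^*b_y-\sum_xh_x(b_x+b_x^*),$$
where $W_{xy}=W_{yx}\ge0$, $\sum_yW_{xy}\le g$ and $0\le h_x\le g+1$.

**(4.1) Lemma.** *Let $W$ be as above and let*
$$H(\xi,\xi')=K-\sum_{x,y}W_{xy}b_x^*b_y-\sum_x(\xi_xb_x-\xi'_xb_x^*).$$
*Let each of $C_1,\dots,C_n$ be an average or minus the adjoint of an average. Let $s_1,\dots,s_n\ge0$ have sum $\beta$. Then*
$$\operatorname{Tr}\prod_{a=1}^n(1+w_aC_a)\,e^{-s_aH(\xi,\xi')}\ne0$$
*whenever all $w_a,\xi_x,\xi'_x$ lie in $\mathbb H\cup\{0\}$. If $H(\xi,\xi')$ is replaced by an admissible Hamiltonian, the trace is a real stable polynomial in $w$.*

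*Proof.* Consider first a product of factors $e^{-sK_0}$, $1+wb_x$ and $1-wb_x^*$, with a separate variable $w\in\mathbb H$ in each factor of the last two kinds. We regard $c_{x\uparrow}$ and $c^*_{x\downarrow}$ as annihilation operators. Up to positive constants, the factors are then the second quantizations of
$$\begin{pmatrix}e^{-st}&0\\0&e^{st}\end{pmatrix},\qquad\begin{pmatrix}1&0\\wE_x&1\end{pmatrix},\qquad\begin{pmatrix}1&-wE_x\\0&1\end{pmatrix},$$
where $t$ is the hopping matrix and $E_x$ is the projection onto the coordinate $x$. Hence the trace is a positive multiple of $\det(1+M)$, where $M$ is the product of these matrices.

Matrices of the first kind preserve the form $\operatorname{Im}\sum_x\overline{v_1(x)}v_2(x)$. The other two increase it by $|v_1(x)|^2\operatorname{Im}w$ and $|v_2(x)|^2\operatorname{Im}w$ respectively. If $Mv=-v$, all these increments vanish, so every triangular factor fixes the vector on which it acts. The remaining factors have a positive definite product, and so $v=0$. The trace is therefore stable.

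Next, take adjacent factors $(1-w_1b_x^*)(1+w_2b_y)$, apply $1-a\,\partial_1\partial_2$, and set $w_1=w_2=0$. This produces the factor $1+ab_x^*b_y$. A factor $1+wC_a$ is obtained from a product of single-site factors by identifying and scaling variables and discarding the nonlinear terms.

By the Lie product formula, the trace in the lemma is a locally uniform limit of polynomials in $(w,\xi,\xi')$ that are stable or zero. It is positive at the origin, so Hurwitz's theorem gives the first claim. Letting $\xi_x\to h_x$ and $\xi'_x\to-h_x$ gives the second. ∎

**(4.2) Susceptibilities.** For the Gibbs state of an admissible $H$, let
$$\langle X;Y\rangle_s=\frac{\operatorname{Tr}e^{-(\beta-s)H}Xe^{-sH}Y}{\operatorname{Tr}e^{-\beta H}}-\langle X\rangle\langle Y\rangle,\qquad\chi(X,Y)=\int_0^\beta\langle X;Y\rangle_s\,ds .$$
The bilinear form $\chi$ is symmetric, and it is positive semidefinite on Hermitian operators. It gives the derivative of $\langle X\rangle$ when $H$ is moved in the direction $-Y$. We have
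$$\chi([H,X],Y)=\langle[Y,X]\rangle.\tag{4.2.1}$$
For Hermitian $Y$ with $\langle Y\rangle=0$ we also have
$$T\chi(Y,Y)\le\langle Y^2\rangle\le T\chi(Y,Y)+\tfrac12\sqrt{\chi(Y,Y)\,\langle[Y,[H,Y]]\rangle}.\tag{4.2.2}$$
This follows in an eigenbasis of $H$ from $1\le x\coth x\le1+|x|$ and the Cauchy–Schwarz inequality.

For an average $A$, we put
$$Y_A=\mathrm i(A-A^*),\qquad\chi_A=\chi(Y_A,Y_A),\qquad\tau_A=\langle A^*A\rangle-\langle A\rangle^2,$$
and we write $Y_x$ for $Y_{b_x}$. Since $H$ is real and symmetric, $\langle A\rangle=\langle A^*\rangle$. Since the state is faithful, $\tau_A>0$.

**(4.3) Lemma.** *For an admissible Hamiltonian,*

(a) $\langle b_x^*;b_y\rangle_0\ge0$ and $\chi(Y_x,Y_y)\ge0$;

(b) $\sum_yh_y\chi(Y_x,Y_y)=2\langle b_x\rangle$, so that $\langle b_x\rangle\ge0$;

(c) $\chi(Y_x,Y_x)\ge c\langle b_x\rangle^2$;

(d) $\tau_A\le C(\chi_A+\sqrt{\chi_A})$ for every average $A$.

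*Proof.* By Lemma 4.1 and (4.0) at the origin, $\langle C_1;C_2\rangle_s\le0$. Hence $\langle Y_A;Y_{A'}\rangle_s$ is a sum of four non-negative terms, one of which is $\langle A^*;A'\rangle_s$. This gives (a) and also $\tau_A\le\langle Y_A^2\rangle$.

The terms of $H$ involving a given site have total norm at most $C$, so (4.2.2) gives (d). Part (b) is (4.2.1) with $Y=Y_x$ and $X$ the total number of particles.

If instead $X$ is the number of particles at $x$, then (4.2.1) and the Cauchy–Schwarz inequality give
$$16\langle b_x\rangle^2\le\chi(Y_x,Y_x)\,\langle[X,[H,X]]\rangle.$$
This proves (c). ∎

**(4.4) Lemma.** *Let $A$ be an average, let $0\le r\le1$, and put $P=(A-r)^*(A-r)$. For an admissible Hamiltonian,*
$$|\chi(A,P)|\le\bigl(\sqrt{\tau_A}+|\langle A\rangle-r|\bigr)\chi_A,\qquad0\le\chi(P,P)\le C\chi_A .$$

*Proof.* Write $\alpha=\langle A\rangle$, $\tau=\tau_A$, $\tilde A=A-\alpha$ and $\sigma=\langle Y_A;Y_A\rangle_s$. Let $f(w)$ be
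$$\operatorname{Tr}\,e^{-(\beta-s)H}(1-w_1\tilde A^*)(1+w_2\tilde A)\,e^{-sH}(1-w_3\tilde A^*)(1+w_4\tilde A)$$
divided by $\operatorname{Tr}e^{-\beta H}$. The maps $w\mapsto w/(1\pm\alpha w)$ preserve $\mathbb H$, so $f$ is stable by Lemma 4.1. It has the form
$$f=1-\sum m_{ab}w_aw_b+\sum m_{abc}w_aw_bw_c+m\,w_1w_2w_3w_4,$$
where $m_{ab}\ge0$, $m_{12}=m_{34}=\tau$ and $m_{13}+m_{14}+m_{23}+m_{24}=\sigma$. Hölder's inequality gives $m\le16$.

At the point $(0,0,y,0)$, inequality (4.0) reads $m_{13}m_{23}y^2-m_{123}y+\tau\ge0$. Hence $|m_{123}|\le\sqrt\tau\,\sigma$, and the same bound holds for the other cubic coefficients.

Averaging (4.0) over the two points $\pm(0,0,\sqrt y,\sqrt y)$, we now get
$$(1-\tau y)(my-\tau)\le\sigma^2y(1+\tau y)\qquad\text{for }y>0.$$
If $m>\tau^2$, the choice $y=m^{-1/2}$ gives $(\sqrt m-\tau)^2\le2\sigma^2$. Thus $m-\tau^2\le12\sigma$ in all cases.

Since $P=\tilde A^*\tilde A+(\alpha-r)(\tilde A+\tilde A^*)+(\alpha-r)^2$, we obtain
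$$|\langle A;P\rangle_s|\le(\sqrt\tau+|\alpha-r|)\sigma,\qquad\langle P;P\rangle_s\le C\sigma.$$
It remains to integrate over $s$. ∎

## 5. Proof of Lemma 2.1

Let $\mathcal N$ be the number operator. For $\zeta\ne0$, conjugation by $\zeta^{-\mathcal N/2}$ multiplies $b_x$ by $\zeta$, multiplies $b_x^*$ by $\zeta^{-1}$, and fixes $K$. We call this a *gauge transformation*.

Let $H$ be $K$ or $H_R$, and let $Z(\Delta)=\operatorname{Tr}e^{-\beta(H-\Delta B)}$. This is an even entire function of exponential type. Lemma 4.1 with $\xi_x=\xi'_x=\mathrm i\Delta$, followed by a gauge transformation, shows that it has no zeros with $\operatorname{Re}\Delta>0$. By Hadamard's theorem,
$$Z(\Delta)=Z(0)\prod_n\bigl(1+\Delta^2/\theta_n^2\bigr),\qquad\theta_n>0.\tag{5.1}$$

For $H=K$, the finite-volume version of $F$ is therefore
$$F_\Lambda(\Delta)=\frac{T\Delta}{|\Lambda|}\sum_n\frac1{\Delta^2+\theta_n^2}.$$
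It is non-decreasing by convexity of the pressure, it is at most 1, and $F_\Lambda(\Delta)/\Delta$ is decreasing. By the Cauchy–Schwarz inequality, $\sqrt x/F_\Lambda(\sqrt x)$ has a non-positive second derivative.

The two monotonicity properties give equicontinuity on compact subsets of $(0,\infty)$. Hence $p$ is differentiable there, and all these properties pass to the limit $L\to\infty$ and then to the limit $T\to0$. Since $p$ is unbounded, $F$ is not identically zero, and so it is positive.

Thus $\psi(x)=\sqrt x/F(\sqrt x)$ is concave and $\psi(x)\ge\sqrt x$. In particular, $\psi$ is strictly increasing. Comparison with the point $9g^2$ shows that its slope is at least $1/(9g)$ wherever $\psi\le2g$. We have $\psi(g^2r^2)=g$ if $r>0$, and $\psi(0+)\ge g$ if $r=0$. It follows that
$$F(ga)\le a-\gamma^3/10\quad\text{if }a>r+\gamma,\qquad F(ga)\ge a+\gamma^3/10\quad\text{if }\gamma\le a<r-\gamma.$$
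For $a\ge\gamma$, the monotonicity properties give $|F(ga\pm\delta)-F(ga)|\le\delta/(g\gamma)$. So any $\delta$ with $\delta+\delta/(g\gamma)<\gamma^3/10$ satisfies (2.1.1) and (2.1.2).

Finally, the pressures at temperatures $T$ and $T'$ differ by at most $|T-T'|\ln4$. If this is at most $\delta^2$, convexity gives $F_T(\Delta)\le F_{T'}(\Delta+\delta)+\delta$. Then $r(T)\le r(T')+\gamma$ by (2.1.1), which proves continuity. ∎

## 6. Pins and the local gap equation

**(6.1) Pins.** Let $\ell=\lfloor\theta R\rfloor$, where $\theta>0$ is so small that $j\ge j(0)/2$ on $[-4\theta,4\theta]^d$. We divide $\mathbb Z/L\mathbb Z$ into $M$ intervals with lengths between $\ell$ and $2\ell$. This divides $\Lambda$ into *tiles* indexed by $I=(\mathbb Z/M\mathbb Z)^d$. Let $D_i$ be the union of the tiles with indices in $i+\{0,1\}^d$. With $r=r(T)$, put
$$A_i=\frac1{|D_i|}\sum_{x\in D_i}b_x,\qquad P_i=(A_i-r)^*(A_i-r).$$

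Let $N=\theta'R^d$ for a small constant $\theta'>0$. A *profile* is a vector $\lambda\in[0,N]^I$, and the corresponding *pinned Hamiltonian* is
$$H_\lambda=H_R+\sum_i\lambda_iP_i .$$
Its coefficients are
$$W^\lambda_{xy}=J_R(x-y)-\sum_{i:\ x,y\in D_i}\frac{\lambda_i}{|D_i|^2},\qquad h_x=r\sum_{i:\ x\in D_i}\frac{\lambda_i}{|D_i|}.$$
We choose $\theta'$ so that $W^\lambda_{xy}\ge0$ for all profiles. Then $H_\lambda$ is admissible, and
$$h_x+r\sum_yW^\lambda_{xy}=gr.\tag{6.1.1}$$

We write $\alpha_i=\langle A_i\rangle$ and $\tau_i=\tau_{A_i}$. Given an integer $q\le\ell$, we divide each tile into boxes, called *cells*, with sides between $q$ and $2q$. For a cell $X$, let $a_X$ be the mean of $\langle b_x\rangle$ over $x\in X$.

**(6.2) Lemma.** *For every $\delta>0$ there are $q$ and $\eta>0$ such that the following holds for all large $R$. Let $H$ be admissible, with $W=W^\lambda$ for some profile and with $h_x$ constant on tiles. Suppose that $\tau_i\le\eta$ for all $i$, and put*
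$$\Delta_x=h_x+\sum_yW_{xy}\langle b_y\rangle.$$
*Then for every cell $X$ and every $x\in X$,*
$$a_X\le F(\Delta_x+\delta)+\delta,\qquad\text{and}\qquad a_X\ge F(\Delta_x-\delta)-\delta\ \text{ if }\Delta_x>\delta .$$

*Proof.* Below, $o(\cdot)$ refers to $R\to\infty$ with $q$ fixed, uniformly in everything else. The entry $W_{xy}$ is at most $CR^{-d}$ and vanishes for $|x-y|>CR$. It changes by $o(R^{-d})$ when $x$ and $y$ move within their cells.

Fix $x\in X$ and put $\Phi=\sum_{y\notin X}W_{xy}(b_y-\langle b_y\rangle)$. The coefficients of $\Phi$ are dominated by those of $C\sum A_i$, where the sum has at most $C$ terms. By Lemma 4.3(a) and the Cauchy–Schwarz inequality, $\langle\Phi^*\Phi\rangle\le C\eta$.

We factor the Fock space into the spaces of $X$ and of its complement. Even operators supported in either set act on the corresponding factor. We have
$$H=(K_X-\Delta_xB_X)+H'-\sum_{y\in X}(\Phi^*b_y+b_y^*\Phi)+H''.$$
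Here $K_X$ and $B_X$ collect the terms of $K$ and $B$ inside $X$, the operator $H'$ acts on the second factor, and $\|H''\|\le|X|(C/q+o(1))$.

Let $\varrho_1,\varrho_2$ be the marginals of the Gibbs state of $H$, and let $S$ denote entropy. In the Gibbs variational principle for $H$, take as a trial state the product of $\varrho_2$ and the Gibbs state of $K_X-\Delta_xB_X$. The terms with $\Phi$ have expectation zero in the trial state, and at most $C\sqrt\eta\,|X|$ in absolute value in the true state. The pressure in the box $X$ differs from $p$ by at most $C/q$. By subadditivity of entropy,
$$\langle K_X-\Delta_xB_X\rangle-TS(\varrho_1)\le|X|\bigl(-p(\Delta_x)+C/q+C\sqrt\eta+o(1)\bigr).$$
For every $\Delta$, the variational principle in $X$ gives
$$\langle K_X-\Delta B_X\rangle-TS(\varrho_1)\ge|X|\bigl(-p(\Delta)-C/q\bigr).$$
We subtract, and we choose $q$ large, $\eta$ small and then $R$ large. This yields
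$$2(\Delta-\Delta_x)a_X\le p(\Delta)-p(\Delta_x)+2\delta^2.$$
Now take $\Delta=\Delta_x\pm\delta$ and use the convexity of $p$. ∎

**(6.3) Lemma.** *For every sufficiently small $\gamma>0$ there are $q$ and $\eta>0$ such that the following holds for all large $R$. Suppose that $r\ge r_0$ and that $\tau_i\le\eta$ for all $i$ in the Gibbs state of $H_\lambda$. Suppose also that either $\lambda\equiv N$ or $a_X\ge\gamma$ for all cells. Then $|a_X-r|\le\gamma$ for all cells.*

*Proof.* Take $\delta$ from Lemma 2.1 and apply Lemma 6.2 with $\delta/2$.

If $\lambda\equiv N$, then $\Delta_x\ge h_x\ge c$. Since $F(\Delta)\ge\min(\Delta/g,r)$, we get $a_X\ge\gamma$ in this case too, provided $\gamma$ is small.

Let $a_-$ and $a_+$ be the smallest and the largest of the numbers $r$ and $a_X$. By (6.1.1) and the slow variation of $W^\lambda$ on cells,
$$ga_--\delta/2\le\Delta_x\le ga_++\delta/2\qquad\text{for all }x.$$
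If $a_+>r$, then $a_+$ is attained at a cell, so $a_+\le F(ga_++\delta)+\delta$. By (2.1.1), $a_+\le r+\gamma$. In the same way, (2.1.2) gives $a_-\ge r-\gamma$. ∎

## 7. The scaling inequality

In this section and the next, $r\ge r_0$, and we consider only profiles with all $\alpha_i>0$.

**(7.1) Scaling the pins.** For $z\in(\mathbb C\setminus\{0\})^I$, let
$$H_\lambda(z)=H_R+\sum_i\lambda_i\bigl(A_i^*A_i-rz_iA_i-rz_i^{-1}A_i^*+r^2\bigr),\qquad\langle X\rangle_z=\frac{\operatorname{Tr}Xe^{-\beta H_\lambda(z)}}{\operatorname{Tr}e^{-\beta H_\lambda(z)}}.$$
By Lemma 4.1, these expectations are holomorphic on $\mathbb H^I$. They are also holomorphic near $\mathbf 1=(1,\dots,1)$, and real at real points there.

By gauge transformations, $\langle A_i\rangle_z$, $\langle A_i^*A_i\rangle_z$ and $\langle A_i^*\rangle_z$ are homogeneous of degrees $-1$, $0$ and $1$. Transposition gives
$$\langle A_i^*\rangle_z=\langle A_i\rangle_{1/z},\qquad\langle A_i^*A_i\rangle_z=\langle A_i^*A_i\rangle_{1/z}.\tag{7.1.1}$$

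For $u\in\mathbb R^I$ near $0$, put
$$G_\lambda(u)=T\ln\operatorname{Tr}e^{-\beta H_\lambda(e^u)}.$$
This is our counterpart of the scaling function $G$ of [Ba10]. Let
$$\chi_{ik}=\chi(Y_{A_i},Y_{A_k}),\qquad\pi_{ik}=-\frac{\partial}{\partial u_k}\ln\langle A_i\rangle_{e^u}\Big|_{u=0}=\frac{r\lambda_k\chi_{ik}}{2\alpha_i}.$$
The last equality uses the invariance of $\chi$ under transposition of both arguments. By Lemma 4.3(a) and (b), the matrix $(\pi_{ik})$ is stochastic. For $u\in\mathbb R^I$, we write
$$\bar u_i=\sum_k\pi_{ik}u_k,\qquad V_i(u)=\sum_k\pi_{ik}(u_k-\bar u_i)^2 .$$

We have $\partial G_\lambda/\partial u_i=r\lambda_i\langle e^{u_i}A_i-e^{-u_i}A_i^*\rangle_{e^u}$. Hence the Hessian of $G_\lambda$ at $0$ is the quadratic form
$$\mathcal E_\lambda(u)=\sum_i2r\lambda_i\alpha_i\,u_i(u_i-\bar u_i)=\frac12\sum_{i,k}\Gamma_{ik}(u_i-u_k)^2,$$
where
$$\Gamma_{ik}=2r\lambda_i\alpha_i\pi_{ik}=r^2\lambda_i\lambda_k\chi_{ik}\ge0.$$
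So $\mathcal E_\lambda$ is the energy of an electrical network on $I$. The next lemma bounds the energy lost when a pin is weakened.

**(7.2) Lemma.** *For all $i\in I$ and $u\in\mathbb R^I$,*
$$\frac{\partial\mathcal E_\lambda(u)}{\partial\lambda_i}\le2r\alpha_i\Bigl((u_i-\bar u_i)^2+\epsilon_iV_i(u)\Bigr),\qquad\text{where}\quad\epsilon_i=\frac{|\alpha_i-r|}r+\frac{2\sqrt{\tau_i}}{r\alpha_i}.$$

*Proof.* Adding a constant to $u$, we may assume that $\bar u_i=0$. We drop the index $i$ from $A$, $\alpha$, $\tau$ and $V$, and we put
$$\alpha(z)=\langle A\rangle_z,\qquad n(z)=\langle A^*A\rangle_z,\qquad\tau(z)=n(z)-\alpha(z)\alpha(1/z).$$
Let $\kappa$ and $\tau''$ be the second derivatives at $s=0$ of $\ln\alpha(e^{su})$ and $\tau(e^{su})$. We have
$$\frac{\partial G_\lambda(su)}{\partial\lambda_i}=re^{su_i}\alpha(e^{su})+re^{-su_i}\alpha(e^{-su})-n(e^{su})-r^2.$$
Differentiating twice in $s$, we get
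$$\frac{\partial\mathcal E_\lambda(u)}{\partial\lambda_i}=2r\alpha u_i^2+2\alpha(r-\alpha)\kappa-\tau''.$$
It therefore suffices to prove that
$$|\kappa|\le V\qquad\text{and}\qquad-\tau''\le4\sqrt\tau\,V.\tag{7.2.1}$$

*Step 1: consequences of stability.* Let $z\in\mathbb H^I$. By Lemma 4.1, $1+w\alpha(z)\ne0$ for all $w\in\mathbb H$. Thus $\operatorname{Im}\alpha(z)\le0$, and the inequality is strict by the open mapping theorem. Put
$$f_1=\frac1{\alpha(z)},\qquad f_2=\frac{n(z)}{\alpha(z)},\qquad f_3=\frac{\sqrt{\tau(z)}}{\alpha(z)}.$$
The function $f_3$ is defined up to sign, and we take the positive root near $\mathbf 1$.

We apply Lemma 4.1 to the factors $(1+w_2^{-1}A^*)(1+w_1A)$ and multiply by $w_2/\alpha(z)$. This gives
$$(w_1+f_1)(w_2+f_2)\ne f_3^2\qquad\text{for all }w_1,w_2\in\mathbb H.\tag{7.2.2}$$
Hence $\operatorname{Im}\bigl(f_2-f_3^2/(w_1+f_1)\bigr)\ge0$. Letting $w_1\to\infty$ gives $\operatorname{Im}f_2\ge0$, and again the inequality is strict. Moreover,
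$$(\operatorname{Im}f_3)^2\le\operatorname{Im}f_1\cdot\operatorname{Im}f_2.\tag{7.2.3}$$
Otherwise there would be a real $\vartheta\ne0$ for which both $w_1=\vartheta f_3-f_1$ and $w_2=\vartheta^{-1}f_3-f_2$ lie in $\mathbb H$, contrary to (7.2.2).

*Step 2: expansion at infinity.* Each $f_a$ is homogeneous of degree one. By (7.1.1), the gradients of $n(z)$ and $\tau(z)$ vanish at $\mathbf 1$. So each $\ln f_a$ has the gradient $(\pi_{ik})_k$ there. Let $\kappa_a$ be the second derivative of $\ln f_a(e^{su})$ at $s=0$. As $\zeta\to\infty$,
$$\frac{f_a(\zeta\mathbf 1+u)}{f_a(\mathbf 1)}=\zeta\,\frac{f_a(\mathbf 1+u/\zeta)}{f_a(\mathbf 1)}=\zeta-\frac{\nu_a}\zeta+O(|\zeta|^{-2}),\qquad\nu_a=\frac{V-\kappa_a}2 .$$
Here $\kappa_1=-\kappa$ and $\nu_3=\nu_1-\tau''/(4\tau)$.

*Step 3: the minimum principle.* Suppose that $\Psi\ge0$ is superharmonic on $\mathbb H$ and that $\Psi(\zeta)-b\operatorname{Im}\zeta\to0$ at infinity, for some real $b$. The minimum principle gives $\Psi(\zeta)\ge b\operatorname{Im}\zeta$. So if $\Psi(\mathrm iy)=by+\nu/y+o(1/y)$, then $\nu\ge0$.

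For $a=1,2$, we apply this to $\operatorname{Im}f_a(\zeta\mathbf 1+u)$ and get $\kappa_a\le V$. The function $1/f_a(1/z)=-1/f_a(-1/z)$ also maps $\mathbb H^I$ to $\mathbb H$. It has the same expansion with $-\kappa_a$ in place of $\kappa_a$. Therefore $|\kappa_a|\le V$. This proves the first half of (7.2.1) and shows that $0\le\nu_1,\nu_2\le V$.

Finally, let
$$\Psi=\operatorname{Im}f_1+\operatorname{Im}f_2-2|\operatorname{Im}f_3|,$$
evaluated at $\zeta\mathbf 1+u$. By (7.2.3), $\Psi\ge0$. The continuous function $|\operatorname{Im}f_3|$ is subharmonic: away from the zeros of $f_3^2$ it is locally the modulus of a harmonic function, and at those zeros it vanishes. Thus $\Psi$ is superharmonic, and we obtain
$$2\sqrt\tau\,\nu_3\le\nu_1+n(\mathbf 1)\nu_2\le2V.$$
Since $\nu_3\ge-\tau''/(4\tau)$, the second half of (7.2.1) follows. ∎

## 8. Removing the pins

Let $\epsilon=1/(48d)$. We call a profile *regular* if $a_X\ge r/2$ for all cells and $\epsilon_i\le\epsilon$ for all $i$.

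**(8.1) Proposition.** *Let $\mathcal L$ be a set of regular profiles with $\lambda_0=N$. Suppose that along with each $\lambda$, it contains all profiles $\lambda'\ge\lambda$. Then $\tau_v\le CN^{-3/8}$ for all $\lambda\in\mathcal L$ and $v\in I$.*

We first note that for $\lambda\in\mathcal L$,
$$\sum_k\Gamma_{ik}\le2N,\qquad\text{and}\qquad\Gamma_{ik}\ge cN\ \text{ if $i,k$ are neighbors and }\lambda_i=\lambda_k=N.\tag{8.1.1}$$
Indeed, the sum equals $2r\lambda_i\alpha_i$. If $i$ and $k$ are neighbors, then $D_i\cap D_k$ contains a tile. Keeping only the terms $\chi(Y_x,Y_x)$ from that tile, we get $\chi_{ik}\ge cR^{-d}$ from Lemma 4.3(a) and (c).

For disjoint $S,S'\subset I$, we define the normalized conductance
$$\mathcal C_\lambda(S,S')=N^{-1}\min\bigl\{\mathcal E_\lambda(u):\ u=1\text{ on }S,\ u=0\text{ on }S'\bigr\}.$$
The minimum is attained at some $u$ with $0\le u\le1$. This $u$ satisfies $u_i=\bar u_i$ whenever $i\notin S\cup S'$ and $\lambda_i>0$.

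**(8.2) Lemma.** *Let $\lambda\in\mathcal L$ and $\Omega\subset I\setminus(S\cup S')$. Let $\lambda'$ be obtained by raising $\lambda$ to $N$ on $\Omega$. Then*
$$\mathcal C_\lambda(S,S')\ge s^{2\epsilon}\,\mathcal C_{\lambda'}(S,S')-s|\Omega|\qquad\text{for }0<s\le1 .$$

*Proof.* Let $\mathcal C(s)$ be the conductance when $\lambda_i$ is replaced by $\max(\lambda_i,sN)$ for $i\in\Omega$. This is a Lipschitz function. For almost every $s$, its derivative may be computed with a minimizer $u$ held fixed. By Lemma 7.2,
$$\mathcal C'(s)\le\epsilon\sum_{i\in\Omega:\ \lambda_i<sN}2r\alpha_iV_i(u).$$
Each summand is at most 1. It is also at most $(sN)^{-1}\sum_k\Gamma_{ik}(u_i-u_k)^2$. Hence $\mathcal C'(s)\le|\Omega|$ and $\mathcal C'(s)\le2\epsilon\,\mathcal C(s)/s$. We integrate the first bound over $[0,s]$ and the second over $[s,1]$. ∎

**(8.3) Lemma.** *If $\lambda\in\mathcal L$, $v\ne0$ and $\lambda_v=N$, then $\mathcal C_\lambda(\{v\},\{0\})\ge c$.*

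*Proof.* Let $Q_\rho(i)$ be the ball of radius $\rho$ about $i$ in the maximum metric of $I$. It is a cube or the whole torus. For every such ball $Q$, the discrete Sobolev–Poincaré inequality gives
$$\Bigl(\sum_{i\in Q}|u_i-u_Q|^6\Bigr)^{1/3}\le C\sum_{i,k\in Q\text{ neighbors}}(u_i-u_k)^2,\tag{8.3.1}$$
where $u_Q$ is the mean of $u$ on $Q$. This is the only place where we use $d\ge3$.

We claim that there is a constant $\rho_0\ge2$ with the following property. If $\rho\ge\rho_0$ is an integer, the balls $Q_\rho(v)$ and $Q_\rho(0)$ are disjoint, and $\lambda\in\mathcal L$ equals $N$ on both, then
$$\mathcal C_\lambda\bigl(Q_\rho(v),Q_\rho(0)\bigr)\ge\sqrt\rho.\tag{8.3.2}$$
The claim is vacuous for $\rho\ge M$. So it suffices to deduce it for $\rho$ from its validity for $\rho'=\rho^6$.

Raise $\lambda$ to $N$ on $Q_{3\rho'}(v)\cup Q_{3\rho'}(0)$, and call the result $\lambda'$. Let $E=\mathcal C_{\lambda'}(Q_\rho(v),Q_\rho(0))$, with minimizer $u$. By (8.1.1) and (8.3.1), in each of the two large balls $u$ is within $1/8$ of its mean, except at no more than $C_1E^3$ points.

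Suppose that $C_1E^3<\rho^3$. The balls of radius $\rho$ have at least $\rho^3$ points each, so the two means are at least $7/8$ and at most $1/8$ respectively. For the same reason, $Q_\rho(v)$ is not contained in $Q_{3\rho'}(0)$. Hence $Q_{\rho'}(v)$ and $Q_{\rho'}(0)$ are disjoint.

Truncate $2u-\frac12$ to the interval $[0,1]$. After at most $2C_1E^3$ of its values are changed, this function equals 1 on $Q_{\rho'}(v)$ and 0 on $Q_{\rho'}(0)$. By (8.1.1) and the claim for $\rho'$,
$$\rho^3\le4E+4C_1E^3 .$$
So $E\ge c\rho$, whether or not $C_1E^3<\rho^3$.

We now apply Lemma 8.2 with $1/s=2(7\rho^6)^d\ge|\Omega|$. The left side of (8.3.2) is at least
$$c\rho^{1-12d\epsilon}-1=c\rho^{3/4}-1.$$
This proves the claim if $\rho_0$ is large enough.

Now let $\lambda$ be as in the lemma. Raise it to $N$ on $Q_{\rho_0}(v)\cup Q_{\rho_0}(0)$, and let $E$ be the resulting conductance between $v$ and $0$. If $E$ is below a small constant, then by (8.1.1) the minimizer varies by at most $1/4$ on each ball. In that case the balls are disjoint, and the same truncation gives $4E\ge\sqrt{\rho_0}$, a contradiction. Hence $E\ge c$. Since now $|\Omega|\le C$ and $2\epsilon<1$, Lemma 8.2 with a small constant $s$ completes the proof. ∎

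**(8.4) Proof of Proposition 8.1.** For $v=0$, the inequality $\pi_{00}\le1$ gives $\chi_{00}\le C/N$, and Lemma 4.3(d) applies.

Let $v\ne0$. We let the strength $s$ of the pin at $v$ vary between $\lambda_v$ and $N$, keeping the other pins fixed. All these profiles lie in $\mathcal L$. Write $\alpha=\alpha_v$ and $\pi=\pi_{vv}$, and let $u$ be the indicator of $v$. Then
$$\mathcal E(u)=2rs\alpha(1-\pi),\qquad\bar u_v=\pi,\qquad V_v(u)=\pi(1-\pi).$$
At $s=N$, Lemma 8.3 gives $1-\pi\ge c$. With primes denoting derivatives in $s$, Lemma 7.2 becomes
$$s\pi'\ge(1-\pi)\bigl((1-\epsilon)\pi+s\alpha'/\alpha\bigr).$$
We have $\alpha'=-\chi(A_v,P_v)$ and $s\chi_{vv}=2\alpha\pi/r$. So Lemma 4.4 gives $|s\alpha'/\alpha|\le2\epsilon\pi$, and therefore
$$s\pi'\ge\tfrac34\,\pi(1-\pi).$$
Integrating from $s$ to $N$, we get $\pi/(1-\pi)\le C(s/N)^{3/4}$. Hence
$$\chi_{vv}\le Cs^{-1/4}N^{-3/4}.\tag{8.4.1}$$

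For $s\ge1$, Lemma 4.3(d) now gives $\tau_v\le CN^{-3/8}$. For $s<1$, we use $\tau_v=\langle P_v\rangle-(\alpha-r)^2$ and $\langle P_v\rangle'=-\chi(P_v,P_v)$. Lemma 4.4 gives $|\tau_v'|\le C\chi_{vv}$. The right side of (8.4.1) is integrable at $0$, so $\tau_v$ changes by at most $CN^{-3/4}$ as $s$ decreases from 1 to $\lambda_v$. ∎

## 9. Proofs of Theorems 1.1, 1.3 and 2.2

Theorems 1.1 and 1.3 follow from Theorem 2.2 with $U=0$, since $r(T)$ is continuous and is positive for $T<T_c$. It remains to prove Theorem 2.2.

**(9.1) One pin orders the whole torus.** Suppose that $r\ge r_0$. We choose a small $\gamma\le r_0/4$ and take $q,\eta$ from Lemma 6.3. Call a profile *good* if $\tau_i\le\eta$ for all $i$ and $|a_X-r|\le2\gamma$ for all cells. If $\gamma$ is small enough and $\eta$ is decreased as necessary, every good profile is regular.

For $0\le s\le N$, let $\mathcal L_s$ be the set of profiles with $\lambda_0=N$ and $\lambda_i\ge s$ for all $i$. Let $\mathcal S$ be the set of those $s$ for which all profiles in $\mathcal L_s$ are good. By continuity, $\mathcal S$ is closed.

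For $\lambda\equiv N$, Lemma 4.3(a) and (b) give $\chi_{A_i}\le C/N$. By Lemma 4.3(d) and Lemma 6.3, we have $N\in\mathcal S$ when $R$ is large.

Let $s\in\mathcal S$. For large $R$, Proposition 8.1 and Lemma 6.3 give the stronger bounds $\tau_i\le\eta/2$ and $|a_X-r|\le\gamma$ on $\mathcal L_s$. The required size of $R$ does not depend on $s$, $L$ or $T$. For fixed $L$ and $T$, the expectations are uniformly continuous in $\lambda$. So $\mathcal S$ is also open in $[0,N]$, and hence $0\in\mathcal S$.

In particular, the profile with a single pin at $0$ is good. Thus $\langle B\rangle\ge(2r-r_0)|\Lambda|$ in the Gibbs state of $H_R+NP_0$. Let $Z(h)=\operatorname{Tr}e^{-\beta(H_R-hB)}$. By convexity of the pressure of the pinned system, and since $0\le NP_0\le4N$,
$$T\ln\frac{Z(h)}{Z(0)}\ge h(2r-r_0)|\Lambda|-4N\qquad\text{for all }h\ge0.\tag{9.1.1}$$

**(9.2) Proof of Part 2.** By (5.1) and (4.2.2), in the Gibbs state of $H_R$,
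$$\ln\frac{Z(h)}{Z(0)}\le h^2\sum_n\theta_n^{-2}=\frac{h^2}{2T}\chi(B,B)\le\frac{h^2}{2T^2}\langle B^2\rangle .$$
Taking $h=8N/(r_0|\Lambda|)$ in (9.1.1), we obtain
$$\langle B^2\rangle\ge\frac{Tr_0^2}{8N}|\Lambda|^2.$$
Gauge invariance gives $\langle B^2\rangle\le2\sum_{x,y}\langle b_x^*b_y\rangle+|\Lambda|$. Since $N$ does not depend on $L$, Part 2 follows.

**(9.3) Proof of Part 1.** Dividing (9.1.1) by $|\Lambda|$ and letting $L\to\infty$, we get
$$p_R(h)-p_R(0)\ge2h\bigl(r(T)-r_0\bigr)\qquad\text{for all }h\ge0.\tag{9.3.1}$$
This also holds when $r(T)<r_0$, because $p_R$ is even and convex.

For the upper bound, let $\delta=\delta(r_0,g)$ be given by Lemma 2.1, and let $h_0=\delta/2$. In the Gibbs state of $H_R-h_0B$, the expectation $a=\langle b_x\rangle$ does not depend on $x$. Lemma 4.3(a) and (b) give $\chi_{A_i}\le2/(h_0|D_i|)$. By Lemma 4.3(d), $\tau_i\to0$ uniformly as $R\to\infty$.

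For large $R$, Lemma 6.2 with $\delta/2$ therefore gives $a\le F(ga+\delta)+\delta$. By (2.1.1), $a\le r(T)+r_0$. By convexity,
$$p_R(h_0)-p_R(0)\le2h_0\bigl(r(T)+r_0\bigr).\tag{9.3.2}$$

Both (9.3.1) and (9.3.2) hold for all $0<T\le T_0$ with the same $R_0$. Since $p_R$ and $r$ are continuous in $T$, they hold at $T=0$ as well. Together with the convexity of $p_R$, they give $|m_R(T)-r(T)|\le r_0$. ∎
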